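\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Witt}{Witt}
\newcommand{\Lring}{\mathcal{L}_{\mathrm{ring}}}
\newcommand{\Lloc}{\mathcal{L}_{\mathrm{loc}}}
\newcommand{\Lval}{\mathcal{L}_{\mathrm{val}}}
\newcommand{\Loag}{\mathcal{L}_{\mathrm{oag}}}
\newcommand{\LO}{\mathcal{L}_{\Omega}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
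\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}

\title[AKE principles for arbitrary ramification]{Ax--Kochen--Ershov principles for henselian fields of arbitrary ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Ax--Kochen--Ershov principles for all henselian valued fields of mixed characteristic $(0,p)$, relative to the value group and a single residue ring such as $\cO/(p)$. Principles of this kind were known when the field is finitely ramified or $\cO/(p)$ is semiperfect; we need neither hypothesis. An extension is elementary, or existentially closed, exactly when the induced extensions of value groups and of the pure rings $\cO/(p)$ are, and the same holds at every level of quantifier alternation. After an explicit enrichment of the residue ring, its theory and that of the pointed value group determine the theory of the field, and its positive existential theory alone determines the existential theory of the field. Finally, we show that $\cO/(p)$ need not be stably embedded, although it is so up to an arbitrarily small loss of precision.
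\end{abstract}

\maketitle

\section{Introduction}

This paper extends the Ax--Kochen--Ershov theorems of Anscombe, Dittmann and Jahnke \cite{ADJ} from finitely ramified fields to all henselian valued fields of mixed characteristic. We reduce elementary equivalence, existential equivalence, elementarity of extensions and existential closedness to the value group and one residue ring of characteristic $p$.

Fix a prime $p$ and an integer $e\geq1$. To a valued field $(K,v)$ of mixed characteristic $(0,p)$ we attach the local ring
\[
R_K=\cO_v/\{x\in\cO_v : x^e\in p\cO_v\}.
\]
For $e=1$ this is $\cO_v/(p)$. If $(K,v)$ has initial ramification $e$, that is, if the interval $(0,v(p)]$ of $vK$ has $e$ elements, then $R_K$ is the residue field $Kv$. We impose no relation between $e$ and $K$; increasing $e$ makes the ring smaller.

A reduction to one residue ring is known for two classes of henselian fields. For finitely ramified fields, Ershov \cite{Ershov} and Ziegler \cite{Ziegler} treated elementary extensions. The principles for $\equiv$, $\equiv_\exists$ and $\preceq_\exists$ form the Main Theorem of \cite{ADJ}, where the first two use an additional predicate on the residue field. For fields with $\cO_v/(p)$ semiperfect, meaning that its Frobenius is surjective, Jahnke and Kartas proved the principles for $\preceq$ and $\preceq_\exists$ \cite[Theorems 5.1.4 and 5.1.10]{JK}. Jahnke, Ketelsen and Vermeulen \cite{JKV} recently added $\equiv$ and $\equiv_\exists$, using Witt vector predicates on $\cO_v/(p)$. Many natural fields belong to neither class, for example the maximal tamely ramified extension of $\QQ_p$ and the henselization of $\mathbb{C}_p(t)$ for the Gauss valuation.

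Let $\Lloc$ be the language of rings with a predicate for the maximal ideal, and let $\LO$ be its expansion by the explicit predicates of Section~\ref{sec:traces}. We write $\preceq_n$ for elementarity with respect to $\Sigma_n$-formulas, so that $\preceq_1$ is $\preceq_\exists$ and $\preceq_\omega$ is $\preceq$.

\begin{mtheorem}
Let $(K,v)$ and $(L,w)$ be any henselian valued fields of mixed characteristic $(0,p)$. Then
\begin{align*}
\underbrace{(K,v)\equiv(L,w)}_{\text{in }\Lval}
&\iff \underbrace{R_K\equiv R_L}_{\text{in }\LO}\ \text{ and }\
\underbrace{(vK,v(p))\equiv(wL,w(p))}_{\text{in }\Loag\text{ with a constant}},\\
\underbrace{(K,v)\equiv_\exists(L,w)}_{\text{in }\Lval}
&\iff \underbrace{R_K\equiv_{\exists^+}R_L}_{\text{in }\LO},
\intertext{where $\exists^+$ refers to positive existential sentences. If $(K,v)\subseteq(L,w)$ and $1\leq n\leq\omega$, then}
\underbrace{(K,v)\preceq_n(L,w)}_{\text{in }\Lval}
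&\iff \underbrace{R_K\preceq_n R_L}_{\text{in }\Lloc}\ \text{ and }\
\underbrace{vK\preceq_n wL}_{\text{in }\Loag}.
\end{align*}
In the last equivalence, $\Lring$ may be used in place of $\Lloc$ if $e=1$ or if both fields have initial ramification $e$.
\end{mtheorem}

The three parts are Corollary~\ref{cor:equiv}, Theorem~\ref{thm:exist} and Theorem~\ref{thm:prec}. Theorem~\ref{thm:sigma} gives a principle for $\Sigma_n$-theories as well. For fields of initial ramification $e$ we recover the principles of \cite{ADJ}. There a single predicate suffices (Remark~\ref{rem:simplify}), whereas in general no finite set of our predicates does (Example~\ref{ex:enrich}). We are not aware of earlier results for $1<n<\omega$ even in the two classes above; compare \cite[Question 6.5]{AF} in residue characteristic zero.

Without a restriction on the field, the available principle for elementary equivalence uses the rings $\cO_v/(p^d)$ for all $d$ at once. It is due to van den Dries \cite[p.~144]{vdD}, following Basarab \cite{Bas78} in the finitely ramified case, and Kartas \cite[Section 2]{Kartas} treats existential theories in the same spirit. For finitely ramified fields, Lee and Lee \cite{LL1,LL2} determined the least length of a residue ring that suffices as a pure ring.

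The known reductions rest on structure theory which is missing in general: Eisenstein extensions of Cohen rings in \cite{ADJ}, tame fields in \cite{JK}, and Witt vector presentations of $\cO_v/(p^d)$ in \cite{JKV}. Like \cite{AK,JK}, we use saturation and coarsening to reach a spherically complete valuation ring with value group $\ZZ$ or $\RR$. The new step concerns value group $\RR$ and an arbitrary residue field. We show that the only obstruction to lifting a homomorphism from such a ring by one order is a single equation $t^p+pu=0$ (Lemma~\ref{lem:step}). Over a suitable base the equation is defined in the base, and there is no obstruction. Without a base, our predicates control it. The argument is elementary. It was suggested by the work of Gabber and Ramero on cotangent complexes of valuation rings \cite[Chapter 6]{GR} and by Gabber's use of $p$-bases in valuation rings \cite[Appendix]{KST}, but uses neither.

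Section~\ref{sec:prelim} fixes notation and recalls the coarsenings we need. Section~\ref{sec:traces} introduces the predicates. The lifting and embedding lemmas occupy Section~\ref{sec:emb}, and the Main Theorem is deduced in Section~\ref{sec:AKE}. In Section~\ref{sec:induced} we show that the pure ring $R_K$ defines every definable set which depends on slightly less than residues in $R_K$. We also give a field in which $\cO_v/(p)$ is not stably embedded, in contrast to the finitely ramified case.

\section{Preliminaries on valued fields of mixed characteristic}\label{sec:prelim}

Valued fields have mixed characteristic $(0,p)$ unless stated otherwise. We use the usual three-sorted language $\Lval$, with sorts for the field, the value group and the residue field. A valuation, its restrictions and its elementary extensions are often denoted by the same letter. For a valuation ring $\cO$ of mixed characteristic put
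\[
\fa(\cO)=\{x\in\cO:x^e\in p\cO\},\qquad R(\cO)=\cO/\fa(\cO),
\]
so that $R_K=R(\cO_v)$. The $\Lloc$-structure $R_K$ is interpreted in $(K,v)$ by fixed quantifier-free formulas.

\begin{remark}\label{rem:loc}
Let $\varpi\in\fm_v$ be nonzero. The maximal ideal of $\cO_v/(\varpi)$ consists of the $x$ with $xy=0$ for some $y\neq0$. Thus it and its complement are defined by fixed existential $\Lring$-formulas. For such rings, $\preceq_n$ with $n\geq1$ therefore means the same in $\Lring$ and in $\Lloc$. This applies to $R_K$ when $e=1$ or $K$ has initial ramification $e$.
\end{remark}

The following known examples explain the shape of the Main Theorem.

\begin{example}
The ring $R_K$ cannot be replaced by the residue field, even for $\preceq_\exists$. Adjoin to $\QQ_p$ all roots of unity and all roots of $p$. The resulting field $K$ is metabelian over $\QQ_p$, so it differs from $\QQ_p^{\mathrm{alg}}$ and is not existentially closed in it. Yet the two fields have the same residue field and value group.
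\end{example}

\begin{example}\label{ex:enrich}
For every $d$ there are algebraic extensions of $\QQ_p$ with pointed value group $(\ZZ[1/p],1)$ and isomorphic rings $\cO/(p^d)$ which are not elementarily equivalent. This is due to Kartas \cite[Propositions 3.6.9 and 7.1.1]{Kartas}; see also \cite[Section 2]{JKV}. So no enrichment of $R_K$ which depends only on one ring $\cO_v/(p^d)$ can give the principle for $\equiv$.
\end{example}

For $x\in K$ let
\[
\nu(x)=\sup\{r\in\QQ: v(x)\geq r\,v(p)\}\in\RR\cup\{\pm\infty\}.
\]
Each condition $\nu(x)\geq r$ with $r\in\RR\cup\{\infty\}$, and each condition $\nu(x)=r$ with $r\in\RR$, is a countable conjunction of $\Lval$-formulas. The sets $\fp_K=\{\nu>0\}$ and $\fq_K=\{\nu=\infty\}$ are prime ideals of $\cO_v$. Let $v_p$ and $v_0$ be the coarsenings of $v$ with these maximal ideals, and let $\bar v$ be the valuation induced by $v$ on the field $Kv_0$, which has characteristic zero. Then $\cO_{v_p}=\{\nu\geq0\}$, and
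\[
V_K=\cO_{v_p}/\fq_K
\]
is a valuation ring of rank one with valuation $\nu$, fraction field $Kv_0$ and residue field $Kv_p$.

\begin{definition}
A \emph{core ring} is a valuation ring $V$ of mixed characteristic whose value group is isomorphic to $\ZZ$ or $\RR$ and which is spherically complete: every chain of closed balls has nonempty intersection. We call $V$ \emph{discrete} or \emph{dense} accordingly, and write $\nu$ for its real valuation with $\nu(p)=1$.
\end{definition}

In a core ring, $\fa(V)=\{\nu\geq1/e\}$ is principal. A ring homomorphism between rank one valuation rings of mixed characteristic preserves divisibility relations between powers of $x$ and powers of $p$. Hence it preserves $\nu$, and in particular is injective and local.

\begin{lemma}\label{lem:core}
Let $(K,v)$ be a valued field.
\begin{enumerate}
\item The ring $R(V_K)$ is the localization of $R_K$ at its nilradical.
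\item If $K$ is $\aleph_1$-saturated, then $V_K$ is a core ring.
\item If $K$ is $\aleph_1$-saturated and $(K,v)\preceq(L,w)$, then $Lw_p/Kv_p$ is separable, $w_0L/v_0K$ is torsion-free, and $\nu(V_L)=\nu(V_K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The nilradical is the image of $\fp_K$, so we must show $\fa(\cO_v)\cO_{v_p}=\{\nu\geq1/e\}$. One inclusion is clear. If $\nu(x)\geq1/e$ and $x\notin\fa(\cO_v)$, then $s=p/x^e$ lies in $\cO_v\setminus\fp_K$, and $(sx)^e=ps^{e-1}$ gives $sx\in\fa(\cO_v)$.

(2) This is well known, compare \cite{AK}. Since radii are real numbers, a chain of balls has a countable cofinal subchain, and saturation provides a point in its intersection. If the value group of $V_K$ is not discrete, then it is dense in $\RR$, and saturation realizes every condition $\nu(x)=r$.

(3) Let $a_1,\dots,a_r\in\cO_v$ have residues which are linearly dependent over $(Lw_p)^p$. After scaling, there are $x_i\in\cO_w$, one of them equal to $1$, and an $N$ such that $(\sum_i a_ix_i^p)^N\in p\cO_w$. Such $x_i$ then exist in $\cO_v$, so the residues are dependent over $(Kv_p)^p$. This proves separability.

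Suppose $|r\beta-\alpha|\leq Nv(p)$ with $\alpha\in vK$, $\beta\in wL$ and $r\geq1$. The same inequality holds for some $\beta'\in vK$ in place of $\beta$, and then $\beta$ and $\beta'$ agree in $w_0L$. This proves torsion-freeness.

The last claim is clear if $V_K$ is dense. Otherwise let $1/r$ be its least positive value. For rationals $0<\lambda<\mu<1/r$, the interval $[\lambda v(p),\mu v(p)]$ contains no element of $vK$, hence none of $wL$. So $1/r$ is also the least positive value of $V_L$.
\end{proof}

\begin{definition}
An $\Lloc$-homomorphism $\varphi\colon R_K\to R_L$ is \emph{admissible} if it maps non-nilpotent elements to non-nilpotent elements, as every embedding does. It then induces $\varphi^\circ\colon R(V_K)\to R(V_L)$. An embedding $\gamma\colon vK\to wL$ of ordered groups is \emph{admissible} if $\gamma(v(p))=w(p)$. It then induces embeddings $\gamma^\circ\colon v_pK\to w_pL$ and $v_0K\to w_0L$. An embedding $(K,v)\to(L,w)$ \emph{roughly induces} the admissible pair $(\varphi,\gamma)$ if it induces $\varphi^\circ$ and $\gamma^\circ$.
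\end{definition}

\begin{lemma}\label{lem:respects}
If $\varphi$ is admissible and $\Psi\colon V_K\to V_L$ is a ring homomorphism lifting $\varphi^\circ$, then $\Psi$ extends to an embedding of valued fields $(Kv_0,\bar v)\to(Lw_0,\bar w)$.
\end{lemma}

\begin{proof}
As $\Psi$ is injective, it extends to fraction fields. Let $x\in\cO_{\bar v}$, and let $y\in\cO_{\bar w}$ represent the image under $\varphi$ of its class. Then $\nu(\Psi(x)-y)\geq1/e$, so $\Psi(x)-y\in\fm_{\bar w}$. Hence $\Psi$ maps $\cO_{\bar v}$ into $\cO_{\bar w}$ and $\fm_{\bar v}$ into $\fm_{\bar w}$.
\end{proof}

An embedding $f\colon M\to N$ of structures is \emph{$n$-elementary} if it preserves and reflects $\Sigma_n$-formulas. Every embedding is $0$-elementary, and $\omega$-elementary means elementary. We use the following form of Keisler's sandwich argument \cite{Keisler}.

\begin{fact}\label{fact:sandwich}
Let $1\leq n<\omega$, let $f\colon M\to N$ be an embedding, and let $M^*\succeq M$ be $\kappa$-saturated for an infinite $\kappa>|N|$. Then $f$ is $n$-elementary if and only if there is an $(n-1)$-elementary embedding $g\colon N\to M^*$ such that $gf$ is the inclusion.
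\end{fact}

Indeed, both conditions say that the $\Pi_{n-1}$-diagram of $N$ is finitely satisfiable in $M$ over $M$.

\section{Expansions in $p$-independent elements and their traces on residue rings}\label{sec:traces}

Let $P_{m,g}$ be the set of multi-indices $I\in\{0,\dots,p^g-1\}^m$, and write $b^I$ for the corresponding monomial in an $m$-tuple $b$. A tuple $b$ in a core ring with residue field $k$ is \emph{$p$-independent} if the residues of the $b^I$, $I\in P_{m,1}$, are linearly independent over $k^p$. A core ring is \emph{basic} if it is dense or its maximal ideal is generated by $p$.

We shall often use that, for an ideal $\fb$ containing $p$ in any ring,
\begin{equation}\label{eq:teich}
x\equiv y \pmod{\fb}\quad\Longrightarrow\quad x^{p^d}\equiv y^{p^d}\pmod{\fb^{d+1}}.
\end{equation}

\begin{lemma}\label{lem:expand}
Let $V$ be a basic core ring and $b$ a $p$-independent $m$-tuple in $V$.
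\begin{enumerate}
\item For all $y_I\in V$ we have $\nu\bigl(\sum_{I\in P_{m,1}}b^Iy_I^p\bigr)=p\min_I\nu(y_I)$.
\item Let $E\subseteq V$ be finite and $d,g\geq1$. Then $b$ extends to a finite $p$-independent tuple $c$, of length $m'$ say, such that each $x\in E$ satisfies
\[
x\equiv\sum_{j=0}^{d-1}\sum_{I\in P_{m',g}}p^jc^Iy_{j,I}^{p^g}\pmod{p^d}
\]
for suitable $y_{j,I}\in V$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), divide by a $y_I$ of least value and pass to the residue field $k$.

For (2), first let $E=\{x\}$ and $d=g=1$. If $V/(p)=k$, adjoin $x$ to $b$ unless its residue already lies in $k^p(\bar b)$. Now let $V$ be dense. The map $T(y)=\sum_Ib^Iy_I^p$ is additive modulo $p$. Put $\rho(y)=\min\{1,\nu(x-T(y))\}$. If $\rho(y)\leq\rho(y')$, then (1) gives $\nu(y_I-y'_I)\geq\rho(y)/p$ for all $I$. So for fixed $I$, the balls $\{z:\nu(z-y_I)\geq\rho(y)/p\}$ form a chain as $y$ varies. Choose $y_I^*$ in its intersection. Then $\rho(y^*)\geq\rho(y)$ for all $y$.

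If $\rho(y^*)=1$ we are done. Otherwise write $x-T(y^*)=z^pa$ with $a$ a unit, using that the value group is $\RR$. If $a$ had the same residue as some $T(y)$, then $\rho(y^*+zy)>\rho(y^*)$, which is impossible. Thus $c=(b,a)$ is $p$-independent, and $x=T(y^*)+az^p$ has the required form.

Representations persist when the tuple is extended, so we may treat several elements in turn. To pass from $g$ to $g+1$ when $d=1$, expand each $y_{0,I}$ by the case $g=1$. To pass from $d$ to $d+1$, divide the error by $p^d$ and expand the quotient modulo $p$.
\end{proof}

The following predicates are modelled on \cite[Definition 3.6]{ADJ}. For $m=0$ they are a variant of the Witt vector predicates of \cite{JKV}.

\begin{definition}
For $d\geq1$ and $m\geq0$ let
\[
F_{d,m}(X,Y)=\sum_{j=0}^{d-1}\sum_{I\in P_{m,d}}p^jX^IY_{j,I}^{p^d}\in\ZZ[X,Y].
\]
For a valuation ring $\cO$ of mixed characteristic, let $\Omega_{d,m}\subseteq R(\cO)^{m+dp^{dm}}$ be the image of the set of tuples $(b,y)$ in $\cO$ with $F_{d,m}(b,y)\in p^d\cO$. The language $\LO$ consists of $\Lloc$ and symbols for all the $\Omega_{d,m}$.
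\end{definition}

On $R_K$, the predicate $\Omega_{d,m}$ is defined by a fixed existential $\Lval$-formula, and it depends only on $\cO_v/(p^d)$.

\begin{lemma}\label{lem:localize}
Every $\LO$-homomorphism $\varphi\colon R_K\to R_L$ is admissible, and $\varphi^\circ$ preserves all the predicates $\Omega_{d,m}$.
\end{lemma}

\begin{proof}
Since $\cO_v\setminus\fp_K$ is closed under powers, admissibility follows once we show that no element $x$ of this set is sent to $0$. Choose $d\geq2$ with $q=p^d\geq2e$. Let $b=-p/x^q\in\cO_v$, $y_{0,1}=x$, $y_{1,0}=1$, and let the other $y_{j,I}$ be zero. Then $F_{d,1}(b,y)=0$. So the image of $(b,y)$ under $\varphi$ has a representative $(b',y')$ with $F_{d,1}(b',y')\in p^2\cO_w$. If $x$ were sent to $0$, every $(y'_{j,I})^q$ except the unit $(y'_{1,0})^q$ would lie in $p^2\cO_w$. Then $F_{d,1}(b',y')$ would have value $w(p)$, a contradiction.

Now let $d,m$ be arbitrary, $q=p^d$ and $N=mq+1$. For a unit $s$ put
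\[
s\ast(b,y)=\bigl(s^qb,\ (s^{N-|I|}y_{j,I})_{j,I}\bigr),\qquad\text{so that}\qquad F_{d,m}(s\ast(b,y))=s^{Nq}F_{d,m}(b,y).
\]
A point of $\Omega_{d,m}$ in $R(V_K)$ is represented by a tuple $(b,y)$ in $\cO_{v_p}$ with $F_{d,m}(b,y)\in p^d\cO_{v_p}$. For a suitable $s\in\cO_v\setminus\fp_K$, the tuple $s\ast(b,y)$ lies in $\cO_v$ and is a zero of $F_{d,m}$ modulo $p^d\cO_v$. Its image under $\varphi$ is therefore represented by a zero $(b',y')$ of $F_{d,m}$ modulo $p^d\cO_w$. If $s'\in\cO_w\setminus\fp_L$ represents the image of $s$, then $s'^{-1}\ast(b',y')$ represents $\varphi^\circ(b,y)$ and is a zero modulo $p^d\cO_{w_p}$.
\end{proof}

\section{Embedding Lemmas}\label{sec:emb}

We first lift homomorphisms to core rings, and then pass to valued fields. Until the end of Proposition~\ref{prop:abs}, $W$ is a core ring and $\fb=\fa(W)$. The first lemma is a form of Ingleton's theorem \cite{Ingleton}.

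\begin{lemma}\label{lem:linear}
A system of linear equations over $W/\fb$, in any number of unknowns, has a solution if every finite subsystem does.
\end{lemma}

\begin{proof}
Write $\fb=\varpi W$ and $A=W/\fb$. We check Baer's criterion for the $A$-module $A$. Let $f\colon\mathfrak c/\fb\to A$ be linear, where $\mathfrak c\supseteq\fb$ is an ideal. For $a\in\mathfrak c$ dividing $\varpi$, the element $f(a)$ is killed by $\varpi/a$, so it is a multiple of $a$. The $c\in W$ with $f(a)=ac$ in $A$ thus form a closed ball. These balls form a chain, and $f$ is multiplication by any point of their intersection. So $A$ is injective.

For a finitely solvable system $\ell_i(x)=c_i$, the rule $\ell_i\mapsto c_i$ defines a linear map on the submodule generated by the $\ell_i$ in the free module on the unknowns. Any extension of this map to the free module is a solution.
\end{proof}

In a basic core ring $V$ the ideal $\{x:x^p\in pV\}$ is principal. If $t$ is a generator and $u=-t^p/p$, we call $(t,u)$ a \emph{distinguished pair}. For dense $V$, any $t$ with $\nu(t)=1/p$ will do; otherwise we may take $(p,-p^{p-1})$.

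\begin{lemma}[Lifting by one order]\label{lem:step}
Let $V$ be a basic core ring with a distinguished pair $(t,u)$. Let $j\geq1$ and let $\psi\colon V\to W/\fb^j$ be a ring homomorphism. Suppose that some representatives $t',u'\in W$ of $\psi(t),\psi(u)$ satisfy
\begin{equation}\label{eq:obs}
t'^p+pu'\in\fb^{j+1}.
\end{equation}
Let $S\subseteq V$, and let $\sigma\colon S\to W/\fb^{j+1}$ be a map lifting $\psi|_S$. Assume that either
\begin{enumerate}
\item[(a)] $S$ is the set of entries of a finite $p$-independent tuple, or
\item[(b)] $S$ is a basic core ring, the residue field of $V$ is separable over that of $S$, and $\sigma$ is a ring homomorphism.
\end{enumerate}
Then $\sigma$ extends to a ring homomorphism $V\to W/\fb^{j+1}$ lifting $\psi$.
\end{lemma}

\begin{proof}
Let $J=\fb^j/\fb^{j+1}$, so that $J^2=0$ and $pJ=0$. Choose any map $\tilde\psi\colon V\to W/\fb^{j+1}$ lifting $\psi$. The elements $\tilde\psi(x)^p$ and $p\tilde\psi(x)$ do not depend on this choice.

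We first lift $\psi$ on $T=\{x^p+py:x,y\in V\}$. This is a subring, being the image of the ghost homomorphism $\theta\colon\Witt_2(V)\to V$ on Witt vectors of length two. The ghost homomorphism of $W/\fb^{j+1}$ factors through $\Witt_2(W/\fb^j)$, so
\[
\theta'\colon\Witt_2(V)\to W/\fb^{j+1},\qquad(x,y)\mapsto\tilde\psi(x)^p+p\tilde\psi(y)
\]
is a ring homomorphism too. If $\theta(x,y)=0$, then $x=zt$ and $y=z^pu$ for some $z\in V$. Hence $\theta'(x,y)=\tilde\psi(z)^p\theta'(t,u)=0$ by \eqref{eq:obs}. Thus $\theta'$ induces a homomorphism $\psi_0\colon T\to W/\fb^{j+1}$ lifting $\psi|_T$.

Next let $b$ be a $p$-independent $m$-tuple, and let $b'$ be any lift of $\psi(b)$ to $W/\fb^{j+1}$. We claim that $\psi_0$ extends to $T[b]$ with $b\mapsto b'$. We must show that $f^{\psi_0}(b')=0$ for every $f\in T[X]$ with $f(b)=0$. This is true for $X_i^p-b_i^p$, so we may assume that
\[
f=\sum_{I\in P_{m,1}}(x_I^p+py_I)X^I.
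\]
Then $\sum_Ib^Ix_I^p\in pV$, so every $x_I^p$ lies in $pV$ by Lemma~\ref{lem:expand}(1). Hence $f=\sum_Ipc_IX^I$ with $c_I\in V$ and $\sum_Ic_Ib^I=0$. It follows that
\[
f^{\psi_0}(b')=p\sum_I\tilde\psi(c_I)b'^I\in pJ=0,
\]
proving the claim.

Now let $E\subseteq V$ be finite. In case (a), let $b^0$ enumerate $S$. In case (b), Lemma~\ref{lem:expand}(2) gives a $p$-independent tuple $b^0$ in $S$ with $E\cap S\subseteq T_0[b^0]$, where $T_0=\{x^p+py:x,y\in S\}$. This tuple remains $p$-independent in $V$ by separability, and $\sigma$ agrees with $\psi_0$ on $T_0$. In both cases extend $b^0$ to a finite $p$-independent tuple $b$ with $E\subseteq T[b]$. The claim yields a homomorphism on $T[b]$ which lifts $\psi$ and sends $b^0$ to $\sigma(b^0)$. It agrees with $\sigma$ on $E\cap S$.

Finally, for $\delta\colon V\to J$, the map $\tilde\psi+\delta$ is a ring homomorphism extending $\sigma$ if and only if
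\begin{align*}
\delta(x+y)-\delta(x)-\delta(y)&=\tilde\psi(x)+\tilde\psi(y)-\tilde\psi(x+y),&\delta(1)&=1-\tilde\psi(1),\\
\delta(xy)-\psi(x)\delta(y)-\psi(y)\delta(x)&=\tilde\psi(x)\tilde\psi(y)-\tilde\psi(xy),&\delta(s)&=\sigma(s)-\tilde\psi(s)
\end{align*}
for all $x,y\in V$ and $s\in S$. Since $J\cong W/\fb$, this is a linear system over $W/\fb$. We have just shown that it is finitely solvable, so Lemma~\ref{lem:linear} applies.
\end{proof}

\begin{proposition}[Lifting over a subring]\label{prop:rel}
Let $V_0\subseteq V$ be core rings with $\nu(V_0)=\nu(V)$ and separable residue field extension. Let $\sigma\colon V_0\to W$ and $\psi\colon V\to W/\fb$ be ring homomorphisms such that $\sigma$ lifts $\psi|_{V_0}$. Then $\sigma$ extends to a ring homomorphism $V\to W$ lifting $\psi$.
\end{proposition}

\begin{proof}
As $W=\varprojlim W/\fb^j$, it suffices to lift $\psi$ successively to homomorphisms $V\to W/\fb^j$ which agree with $\sigma$ on $V_0$. If the rings are dense, choose a distinguished pair $(t,u)$ in $V_0$. It is distinguished in $V$, and at every stage \eqref{eq:obs} holds with $t'=\sigma(t)$ and $u'=\sigma(u)$. So Lemma~\ref{lem:step}(b) applies.

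If the rings are discrete, then $V$ is flat over $V_0$ and its closed fibre is a separable field extension. Hence $V$ is formally smooth over $V_0$ for the adic topology \cite[Theorems 26.9 and 28.10]{Matsumura}, which is precisely the lifting property required.
\end{proof}

\begin{proposition}[Lifting without a base]\label{prop:abs}
Let $V$ be a core ring, and let $\psi\colon R(V)\to R(W)$ be a ring homomorphism preserving all the $\Omega_{d,m}$. For every $d$ there is a ring homomorphism $V\to W/\fb^d$ lifting $\psi$.
\end{proposition}

\begin{proof}
We may assume that $d$ is large. Put $q=p^d$.

Suppose $V$ is dense. Choose $s$ with $\nu(s)=1/q$, and let $(t,u)$ be the distinguished pair with $t=s^{q/p}$. By Lemma~\ref{lem:expand}(2) we can write
\begin{equation}\label{eq:u}
u=\sum_{j=1}^{d-1}\sum_{I\in P_{m,d}}p^{j-1}b^Iy_{j,I}^q+p^{d-1}z
\end{equation}
with $b$ a $p$-independent $m$-tuple. Put $y_{0,0}=s$ and $y_{0,I}=0$ for $I\neq0$. Then $F_{d,m}(b,y)+p^dz=t^p+pu=0$. So $\psi(b,y)$ has a representative $(b',y')$ in $W$ with $F_{d,m}(b',y')\in p^dW$.

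We construct lifts $\psi_i\colon V\to W/\fb^i$ with $b\mapsto b'$ for $i=1,\dots,d$. Suppose $\psi_i$ is given and $i<d$. Choose representatives $y'',z''$ of $\psi_i(y),\psi_i(z)$, with $y''_{0,I}=0$ for $I\neq0$. Let $t'=(y''_{0,0})^{q/p}$, and let $u'$ be the right-hand side of \eqref{eq:u} evaluated at $b',y'',z''$. These represent $\psi_i(t)$ and $\psi_i(u)$. Since $y''\equiv y'$ modulo $\fb$, \eqref{eq:teich} gives
\[
t'^p+pu'=F_{d,m}(b',y'')+p^dz''\equiv F_{d,m}(b',y')\equiv0\pmod{\fb^d}.
\]
Thus \eqref{eq:obs} holds, and Lemma~\ref{lem:step}(a) provides $\psi_{i+1}$.

Suppose $V$ is discrete; here we follow the idea of \cite[Lemma 4.6]{ADJ}. By Cohen's structure theorem \cite[Theorem 11]{Cohen}, $V=C[\pi]\cong C[X]/(f)$, where $C$ is a complete unramified discrete valuation ring and $f$ is monic. We may assume $q>\deg f$. Expanding the coefficients of $f$ by Lemma~\ref{lem:expand}(2), we find a $p$-independent $m$-tuple $b$ in $C$ and a tuple $y$ in $C$ with
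\[
f(X)\equiv F_{d,m+1}((b,X),y)\pmod{p^dC[X]}.
\]
So $\psi(b,\pi,y)$ has a representative $(b',\pi',y')$ with $F_{d,m+1}((b',\pi'),y')\in p^dW$. For the distinguished pair $(p,-p^{p-1})$ of $C$, condition \eqref{eq:obs} always holds. Hence Lemma~\ref{lem:step}(a) gives a lift $\psi_d\colon C\to W/\fb^d$ with $b\mapsto b'$. By \eqref{eq:teich} we have $f^{\psi_d}(\pi')=0$ in $W/\fb^d$, so $\pi\mapsto\pi'$ extends $\psi_d$ to $V$.
\end{proof}

To pass from core rings to fields we use Basarab's embedding theorem \cite[Theorem 2.1]{Bas91}, in the form in which it is applied in \cite[Lemma 4.12]{ADJ}.

\begin{fact}\label{fact:basarab}
Let $(K,v_0)$ and $(L,w_0)$ be henselian valued fields of residue characteristic zero with a common henselian valued subfield $K_0$. Suppose that every pseudo-Cauchy sequence in $L$ with at most $|K|$ terms has a pseudolimit in $L$. Put $G_K=K^\times/(1+\fm_{v_0})$, an extension of $v_0K$ by $(Kv_0)^\times$, and define $G_{K_0}$ and $G_L$ likewise. Let $\chi\colon G_K\to G_L$ be a homomorphism over $G_{K_0}$ which restricts to a field embedding $Kv_0\to Lw_0$ and induces an embedding of ordered groups $v_0K\to w_0L$. Then $\chi$ is induced by an embedding $(K,v_0)\to(L,w_0)$ over $K_0$.
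\end{fact}

\begin{lemma}\label{lem:glue}
Let $(K,v)$ and $(L,w)$ be henselian, with $L$ being $|K|^+$-saturated. Let $K_0$ be a common valued subfield such that $(K_0,v_0)$ is henselian and $v_0K/v_0K_0$ is torsion-free. Let $(\varphi,\gamma)$ be an admissible pair with $\gamma^\circ$ the identity on $v_pK_0$. Suppose that $\varphi^\circ$ lifts to a ring homomorphism $\Psi\colon V_K\to V_L$ over $V_{K_0}$. Then some embedding $(K,v)\to(L,w)$ over $K_0$ roughly induces $(\varphi,\gamma)$.
\end{lemma}

\begin{proof}
The subgroups $(Kv_0)^\times$ and $G_{K_0}$ of $G_K$ intersect in $(K_0v_0)^\times$. So $\Psi$ and the identity of $G_{K_0}$ define a homomorphism $\chi$ from their product $H$ to $G_L$. It satisfies
\begin{equation}\label{eq:compat}
w_p\circ\chi=\gamma^\circ\circ v_p.
\end{equation}
On $G_{K_0}$ this holds by assumption. On $(Kv_0)^\times$ it holds because $\Psi$ and $\gamma^\circ$ both preserve $\nu$, and a $w_p$-value with finite $\nu$ is determined by $\nu$.

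We extend $\chi$ to $G_K$, keeping \eqref{eq:compat}. The group $G_K/H\cong v_0K/v_0K_0$ is torsion-free. If $H\subseteq H'\subseteq G_K$ and $H'/H$ is finitely generated, then it is free, and we extend $\chi$ to $H'$ by sending lifts of a basis to any elements with the required $w_p$-values. Now an extension to $G_K$ amounts to a family $(z_g)_{g\in G_K}$ in $L^\times$ with
\[
\nu(z_gz_{g'}/z_{gg'}-1)=\infty,\qquad\nu(z_h/c_h-1)=\infty,\qquad\nu(z_g/d_g)=0
\]
for $g,g'\in G_K$ and $h\in H$. Here $c_h$ is a fixed representative of $\chi(h)$, and $d_g$ is a fixed element with $w_p(d_g)=\gamma^\circ(v_p(g))$. These conditions form a finitely satisfiable partial type in at most $|K|$ variables and parameters, so the extension exists by saturation.

By \eqref{eq:compat}, $\chi$ induces the same embedding $v_0K\to w_0L$ as $\gamma$ does. A pseudo-Cauchy sequence for $w_0$ with at most $|K|$ terms is pseudo-Cauchy for $w$. It has a $w$-pseudolimit by saturation, and this is a $w_0$-pseudolimit. Thus Fact~\ref{fact:basarab} gives an embedding $(K,v_0)\to(L,w_0)$ over $K_0$ inducing $\chi$. It induces $\Psi$ and $\gamma^\circ$, and by Lemma~\ref{lem:respects} it respects $v$ and $w$.
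\end{proof}

\begin{lemma}[Embeddings over a valued subfield]\label{lem:embrel}
Let $(K,v)$ and $(L,w)$ be henselian, with a common valued subfield $K_0\preceq L$. Suppose that $K_0$ and $K$ are $\aleph_1$-saturated and $L$ is $|K|^+$-saturated. Let $(\varphi,\gamma)$ be an admissible pair such that $\varphi^\circ$ is the identity on $R(V_{K_0})$ and $\gamma^\circ$ is the identity on $v_pK_0$. Then some embedding $(K,v)\to(L,w)$ over $K_0$ roughly induces $(\varphi,\gamma)$.
\end{lemma}

\begin{proof}
The map $\varphi^\circ$ embeds $Kv_p$ into $Lw_p$ over $K_0v_p$. The map $\gamma^\circ$ embeds $v_0K$ into $w_0L$ over $v_0K_0$, and shows that $\nu(V_K)\subseteq\nu(V_L)$. Apply Lemma~\ref{lem:core}(3) to $K_0\preceq L$. It follows that $Kv_p/K_0v_p$ is separable, $v_0K/v_0K_0$ is torsion-free, and $\nu(V_K)=\nu(V_{K_0})$. By Proposition~\ref{prop:rel}, $\varphi^\circ$ lifts to a homomorphism $V_K\to V_L$ over $V_{K_0}$. Now use Lemma~\ref{lem:glue}.
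\end{proof}

\begin{lemma}[Embeddings without a base]\label{lem:embabs}
Let $(K,v)$ and $(L,w)$ be henselian, with $K$ being $\aleph_1$-saturated and $L$ being $|K|^+$-saturated. Let $\varphi\colon R_K\to R_L$ be an $\LO$-homomorphism.
\begin{enumerate}
\item The map $\varphi^\circ$ lifts to a ring homomorphism $V_K\to V_L$.
\item For every admissible $\gamma\colon vK\to wL$, some embedding $(K,v)\to(L,w)$ roughly induces $(\varphi,\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in V_K$ fix $c_x\in\cO_{w_p}$ representing the image of $x$ under $\varphi^\circ$. A lift amounts to a family $(z_x)_{x\in V_K}$ in $L$ with $\nu(z_x-c_x)\geq1/e$ and
\[
\nu(z_x+z_y-z_{x+y})=\nu(z_xz_y-z_{xy})=\nu(z_1-1)=\infty.
\]
This partial type is finitely satisfiable by Lemma~\ref{lem:localize} and Proposition~\ref{prop:abs}, so it is realized. This proves (1). Part (2) follows from Lemma~\ref{lem:glue} with $K_0=\QQ$, on which $v_0$ is trivial.
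\end{proof}

\section{Ax--Kochen--Ershov principles}\label{sec:AKE}

All valued fields in this section are henselian.

\subsection{Relative model completeness and existential closedness}

The embeddings of the last section induce the prescribed maps only roughly. This turns out to be enough.

\begin{proposition}\label{prop:key}
Let $0\leq n\leq\omega$, and let $(K,v)$ and $(L,w)$ be $\aleph_1$-saturated. Suppose that an embedding $\iota\colon(K,v)\to(L,w)$ roughly induces an admissible pair $(\varphi,\gamma)$, where $\varphi$ is an $n$-elementary $\Lloc$-embedding and $\gamma$ is an $n$-elementary $\Loag$-embedding. Then $\iota$ is $n$-elementary.
\end{proposition}

\begin{proof}
It suffices to treat finite $n$. We use induction, the case $n=0$ being trivial. Let $n\geq1$ and take an $|L|^+$-saturated $K^*\succeq K$. By Fact~\ref{fact:sandwich} there are $(n-1)$-elementary embeddings
\[
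\varphi_1\colon R_L\to R_{K^*},\qquad\gamma_1\colon wL\to vK^*
\]
such that $\varphi_1\varphi$ and $\gamma_1\gamma$ are the inclusions. The pair $(\varphi_1,\gamma_1)$ is admissible. Identify $K$ with a subfield of $L$ by $\iota$. Since $\iota$ induces $\varphi^\circ$ and $\gamma^\circ$, the maps $\varphi_1^\circ$ and $\gamma_1^\circ$ are the identity on $R(V_K)$ and $v_pK$. So Lemma~\ref{lem:embrel} gives an embedding $\iota_1\colon L\to K^*$ over $K$ which roughly induces $(\varphi_1,\gamma_1)$. By induction $\iota_1$ is $(n-1)$-elementary, and by Fact~\ref{fact:sandwich} $\iota$ is $n$-elementary.
\end{proof}

\begin{theorem}[Ax--Kochen--Ershov Principle 1: extensions]\label{thm:prec}
Let $(K,v)\subseteq(L,w)$ and $1\leq n\leq\omega$. Then $(K,v)\preceq_n(L,w)$ if and only if $R_K\preceq_nR_L$ in $\Lloc$ and $vK\preceq_nwL$ in $\Loag$.
\end{theorem}

\begin{proof}
The forward direction holds because the ring and the group are interpreted by quantifier-free formulas. For the converse, replace both fields by their ultrapowers along one nonprincipal ultrafilter on $\mathbb N$. This changes neither the hypotheses nor the conclusion, and makes the fields $\aleph_1$-saturated. Now apply Proposition~\ref{prop:key} to the inclusions.
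\end{proof}

Together with Remark~\ref{rem:loc}, this proves the last part of the Main Theorem.

\begin{remark}
For $n\geq1$ and any nonzero $\varpi\in\fp_K$, Theorem~\ref{thm:prec} also holds with the pure rings $\cO_v/(\varpi)\subseteq\cO_w/(\varpi)$. Suppose first that $\varpi$ divides $p$. Lemmas~\ref{lem:linear} and~\ref{lem:step} and Proposition~\ref{prop:rel} use only that $\fb$ is a proper principal ideal containing $p$. So we may name $\varpi$ by a constant and repeat the proof with $(\varpi)$ in place of $\fa$. If instead $p$ divides $\varpi$, then the ideal $(p)$ of $\cO/(\varpi)$ is the annihilator of $\varpi/p$, and we reduce to the case $e=1$.
\end{remark}

\subsection{Relative completeness}

Call an $\LO$-sentence \emph{$\Sigma_n^+$} if it has the form $\exists x\,(\alpha\wedge\beta)$, where $x$ is a tuple, $\alpha$ is a conjunction of atomic $\LO$-formulas, and $\beta$ is a $\Pi_{n-1}$-formula of $\Lloc$. The new predicates thus occur only positively, and only under the outermost block of quantifiers.

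\begin{theorem}[Ax--Kochen--Ershov Principle 2: bounded alternation]\label{thm:sigma}
Let $1\leq n<\omega$. Then $\Th_{\Sigma_n}(K,v)\subseteq\Th_{\Sigma_n}(L,w)$ if and only if
\[
\Th_{\Sigma_n^+}(R_K)\subseteq\Th_{\Sigma_n^+}(R_L)\quad\text{and}\quad\Th_{\Sigma_n}(vK,v(p))\subseteq\Th_{\Sigma_n}(wL,w(p)).
\]
\end{theorem}

\begin{proof}
The sentences on the right translate into $\Sigma_n$-sentences of $\Lval$, which gives the forward direction. For the converse we may assume that $K$ is $\aleph_1$-saturated and $L$ is $|K|^+$-saturated. The positive atomic $\LO$-diagram of $R_K$, together with its $\Pi_{n-1}$-diagram in $\Lloc$, is finitely satisfiable in $R_L$. A realization is an $\LO$-homomorphism $\varphi\colon R_K\to R_L$ which is an $(n-1)$-elementary $\Lloc$-embedding. In the same way we obtain an admissible $(n-1)$-elementary embedding $\gamma\colon vK\to wL$. By Lemma~\ref{lem:embabs}, some embedding $K\to L$ roughly induces $(\varphi,\gamma)$. It is $(n-1)$-elementary by Proposition~\ref{prop:key}, so it preserves $\Sigma_n$-sentences.
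\end{proof}

Letting $n$ vary, and using interpretability for the forward direction, we obtain the following.

\begin{corollary}[Ax--Kochen--Ershov Principle 3: relative completeness]\label{cor:equiv}
We have $(K,v)\equiv(L,w)$ if and only if $R_K\equiv R_L$ in $\LO$ and $(vK,v(p))\equiv(wL,w(p))$.
\end{corollary}

\begin{remark}\label{rem:simplify}
The predicates are used only to obtain the lift in Lemma~\ref{lem:embabs}(1). In two cases less is needed.
\begin{enumerate}
\item If both fields have initial ramification $e$, then \cite[Lemma 4.6]{ADJ} provides the lift for homomorphisms preserving the single existentially definable predicate of that paper. For these fields, Theorem~\ref{thm:sigma} therefore holds with that predicate in place of the $\Omega_{d,m}$.
\item Suppose both fields contain a compatible system of roots $p^{1/p^i}$, $i\geq1$. Then $(K,v)\equiv(L,w)$ as soon as the pointed value groups are elementarily equivalent and $R_K\equiv R_L$ as rings with constants for the classes of these roots. Indeed, $V_K$ is dense, with distinguished pair $(p^{1/p},-1)$. If $\varphi$ preserves the constants, then by \eqref{eq:teich} any lift of $\varphi^\circ$ modulo $\fb^j$ sends $p^{1/p}=(p^{1/p^{j+1}})^{p^j}$ to $p^{1/p}$. So \eqref{eq:obs} holds at every stage. No semiperfectness is needed.
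\end{enumerate}
\end{remark}

\subsection{Relative existential completeness and Hilbert's 10th problem}

For existential theories the value group can be dropped. We need the following known reduction (compare \cite[Section 2]{Kartas}), and include a proof.

\begin{lemma}\label{lem:excore}
The valued fields $(K,v)$ and $(Kv_0,\bar v)$ have the same existential theory.
\end{lemma}

\begin{proof}
As $v_0$ is henselian of residue characteristic zero, we may identify $k=Kv_0$ with a field of representatives in $\cO_{v_0}$. Then $v|_k=\bar v$, which gives one inclusion.

An existential sentence true in $(K,v)$ follows from a true statement of this form: there is a tuple $z$ of nonzero elements which satisfies given polynomial equations over $\ZZ$, with certain entries in the valuation ring and certain entries in the maximal ideal. Fix such a tuple in $K$. By resolution of singularities in characteristic zero \cite{Hironaka} and the valuative criterion of properness, there is a smooth $k$-algebra $S\subseteq\cO_{v_0}$ with fraction field $k(z)$ which contains all the $z_i$ lying in $\cO_{v_0}$. The residue map of $v_0$ defines a $k$-point $P$ of $\operatorname{Spec}S$.

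Since $\bar v$ is henselian and nontrivial, the implicit function theorem shows that the $k$-points in any $\bar v$-neighbourhood of $P$ are Zariski dense. Choose a $k$-point $Q$ at which all $z_i$ are defined and nonzero, so close to $P$ that $z_i(Q)-z_i(P)\in\fm_{\bar v}$ whenever $z_i\in S$. Then $z(Q)$ satisfies the same conditions in $(k,\bar v)$.
\end{proof}

\begin{theorem}[Ax--Kochen--Ershov Principle 4: relative existential completeness]\label{thm:exist}
We have
\[
\Th_\exists^{\Lval}(K,v)\subseteq\Th_\exists^{\Lval}(L,w)\iff\Th_{\exists^+}^{\LO}(R_K)\subseteq\Th_{\exists^+}^{\LO}(R_L).
\]
\end{theorem}

\begin{proof}
The forward direction holds since the predicates are existentially definable. Conversely, assume that $K$ is $\aleph_1$-saturated and $L$ is $|K|^+$-saturated. Then there is an $\LO$-homomorphism $R_K\to R_L$. By Lemmas~\ref{lem:embabs}(1) and~\ref{lem:respects}, $(Kv_0,\bar v)$ embeds into $(Lw_0,\bar w)$. Now apply Lemma~\ref{lem:excore} to both fields.
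\end{proof}

\begin{corollary}
The theory of $(K,v)$ is decidable if and only if the $\LO$-theory of $R_K$ and the theory of $(vK,v(p))$ are decidable. The existential theory of $(K,v)$ and the positive existential $\LO$-theory of $R_K$ are many-one equivalent.
\end{corollary}

\begin{proof}
We argue as in \cite[Corollary 5.4 and Theorem 5.11]{ADJ}. Our interpretations are effective, and the theory $T$ of henselian valued fields of mixed characteristic $(0,p)$ is computably axiomatized. By Corollary~\ref{cor:equiv}, $T$ becomes complete once the theories of the ring and the pointed group are added. This gives the first claim. By Theorem~\ref{thm:exist} and compactness, every existential sentence is equivalent modulo $T$ to the translation of a positive existential $\LO$-sentence. Such a sentence can be found by searching through proofs.
\end{proof}

\section{Induced structure on the residue ring}\label{sec:induced}

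In a finitely ramified henselian field, the residue field is stably embedded as a pure field \cite[Theorem 6.2]{ADJ}. This is the case of initial ramification $e$ in the next theorem, since then the elements of value at least $\lambda v(p)$ form the maximal ideal.

\begin{theorem}\label{thm:SE}
Let $(K,v)$ be henselian and let $\lambda$ be rational with $0<\lambda<1/e$. Let $X\subseteq\cO_v^r$ be definable with parameters, and invariant under translation by tuples whose entries have value at least $\lambda v(p)$. Then the image of $X$ in $R_K^r$ is $\Lring$-definable with parameters. If $X$ is definable without parameters, then its image is $\LO$-definable without parameters.
\end{theorem}

\begin{proof}
Both conclusions descend from elementary extensions, so we may assume that $K$ is $\aleph_1$-saturated. Let $K_1\succeq K$ be $\aleph_1$-saturated. Let $a,a'$ be tuples in its valuation ring whose classes have the same $\Lring$-type over $R_K$. By compactness it suffices to show that $a\in X$ if and only if $a'\in X$, where $X$ is interpreted in $K_1$.

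Take a $|K_1|^+$-saturated $K_2\succeq K_1$. There is an elementary embedding $\varphi\colon R_{K_1}\to R_{K_2}$ over $R_K$ which sends the class of $a$ to that of $a'$. It is also $\Lloc$-elementary, since the maximal ideal is definable. Let $\gamma$ be the inclusion of value groups. By Lemma~\ref{lem:embrel}, some embedding $\iota\colon K_1\to K_2$ over $K$ roughly induces $(\varphi,\gamma)$. It is elementary by Proposition~\ref{prop:key}, so $a\in X$ if and only if $\iota(a)\in X$. The entries of $\iota(a)-a'$ satisfy $\nu\geq1/e>\lambda$, so this is equivalent to $a'\in X$.

For the second assertion, use $\LO$-types over the empty set and Lemma~\ref{lem:embabs} in the same argument.
\end{proof}

The theorem fails for $\lambda=1/e$, as the following example with $e=1$ shows. It fails even if $R_K$ is given the full structure induced by the valued field.

\begin{example}\label{ex:notSE}
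Give $\QQ^{\mathrm{alg}}$ a $p$-adic valuation with $v(p)=1$. Extend it to the rational function field $\QQ^{\mathrm{alg}}(b)$ so that $v(b)\in(0,1)$ is irrational, and let $K$ be the henselization. For an element $c$, let $S_c$ be the image in $(\cO/(p))^2$ of
\[
\{(x,z)\in\cO^2:x^pz=c\}.
\]
We claim that $S_b$ is not defined in $K$ by any $\Lval$-formula with parameters from $\cO_v/(p)$. Thus $\cO_v/(p)$ is not stably embedded.

Let $K^*\succeq K$ be $\aleph_1$-saturated, with valuation ring $\cO^*$. Since $v(b)$ is a limit of rationals from below, there is $x\in\cO^*$ such that $z=b/x^p$ has positive infinitesimal value. Put $b'=b(1+pz^{-2})$. As $v(b')=v(b)$, the assignment $b\mapsto b'$ extends to an embedding $\sigma\colon K\to K^*$ over $\QQ^{\mathrm{alg}}$ which is the identity on $vK$.

We show that $\sigma$ is also the identity on $\cO_v/(p)$. Consider a monomial $cb^i\in\cO_v$ with $c\in\QQ^{\mathrm{alg}}$ nonzero and $i\in\ZZ\setminus\{0\}$. Its value is a positive real number, so
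\[
\sigma(cb^i)-cb^i\in cb^i\,pz^{-2}\cO^*\subseteq p\cO^*.
\]
Every element of the valuation ring of $\QQ^{\mathrm{alg}}(b)$ is a quotient $f/g$ with $v(g)=0$, where $f$ and $g$ are sums of monomials of nonnegative value. Since a valued field of rank one is dense in its henselization, $\sigma$ fixes $\cO_v/(p)$. By Theorem~\ref{thm:prec}, $\sigma$ is elementary.

If $S_b$ were definable over $\cO_v/(p)$, we would therefore have $S_b=S_{b'}$ in $K^*$. The class of $(x,z)$ lies in $S_b$. Suppose that $x'^pz'=b'$ with $x'\equiv x$ modulo $p\cO^*$. From $v(x)<1/p$ we get $v(x'/x-1)>1-1/p$, and hence $(x/x')^p\in1+p\cO^*$. Thus
\[
z'=z(1+pz^{-2})(x/x')^p\equiv z+p/z\not\equiv z\pmod{p\cO^*}.
\]
So the class of $(x,z)$ does not lie in $S_{b'}$, which proves the claim.
\end{example}

\end{document}
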